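\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,bm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\pitop}{\pi^{\mathrm{top}}}
\newcommand{\Msm}{\mathsf{M}^{\mathrm{sm}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
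\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[A short proof of the Tate conjecture for K3 surfaces]{A short proof of the Tate conjecture\\ for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Tate conjecture for K3 surfaces over finitely generated fields of any characteristic. As in Madapusi Pera's proof, divisors are produced from special endomorphisms of a Kuga-Satake abelian variety, but we use neither integral canonical models of Shimura varieties nor $p$-adic comparison theorems. Two observations take their place. The $p$-adic period of a non-isotropic class always has a zero on the deformation space of the surface. And a polarized abelian variety in characteristic $p$ inherits only finitely many spaces of special endomorphisms from its lifts.
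\end{abstract}

\maketitle

\section*{Introduction}

This paper gives a new proof of the following result.

\begin{introthm}\label{main}
Let $k$ be a finitely generated field, let $\Gamma=\Gal(k^{\sep}/k)$, and let $\ell\neq\operatorname{char}k$ be a prime. For every K3 surface $X$ over $k$, the first Chern class induces an isomorphism
\[
 \Pic(X)\otimes\Q_\ell\xrightarrow{\ \simeq\ }H^2\bigl(X_{k^{\sep}},\Q_\ell(1)\bigr)^{\Gamma}.
\]
\end{introthm}

The theorem is the work of many people:
\begin{enumerate}
\item In characteristic $0$ it follows from the Kuga-Satake construction and Faltings's theorem; cf.~\cite{And96}.
\item Over finite fields, the elliptic case is due to Artin and Swinnerton-Dyer~\cite{ASD73}. In characteristic at least $5$, the finite height case is due to Nygaard and Ogus~\cite{Nyg83,NO85}, and the supersingular case to Maulik~\cite{Mau14} and Charles~\cite{Cha13}.
\item Madapusi Pera~\cite{MP15} proved it for all finitely generated fields of odd characteristic. His method was carried over to characteristic $2$ in \cite{KM16,IIK21}.
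\item Charles~\cite{Cha16} found another proof over finite fields, using moduli of twisted sheaves. It is very short if the Picard number is known to be at least $2$. Otherwise it needs characteristic at least $5$ and a Kuga-Satake construction for symplectic fourfolds in mixed characteristic.
\end{enumerate}

We keep the two-step plan of \cite{MP15}: special endomorphisms of a Kuga-Satake abelian variety come from divisors, and they span the Tate classes. There, both steps rest on integral canonical models of Shimura varieties~\cite{MP16}. The first also needs the \'etaleness of an integral period map, obtained from absolute Hodge cycles and $p$-adic Hodge theory. The second needs a theorem of Kisin~\cite{Kis17}, an $\ell$-independence hypothesis and a reduction to finite fields. We use none of these, and we use no Borcherds products or moduli of sheaves. Shimura varieties enter only as complex varieties.

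Apart from classical facts about K3 surfaces, abelian varieties and Hodge structures, we need the finiteness theorem of Tate, Zarhin and Mori for isogeny classes (Faltings's theorem in characteristic $0$), and the extension theorem of Vasiu and Zink over a smooth base. Inputs of both kinds also occur in \cite{MP15}. We further quote a connectedness lemma from rigid geometry and, for the finitely many singular points of the moduli space, Artin's theorem on supersingular families.

\subsection*{From special endomorphisms to divisors}
Lift a polarized K3 surface $X$ to characteristic $0$, form its Kuga-Satake abelian variety, and reduce. We call an endomorphism $f$ of the reduction special if its de Rham realization \emph{at this one lift} lies in the primitive cohomology of the surface. Then $f$ defines a horizontal class on the $p$-adic polydisc of all lifts. The main new point is the following statement, made precise in (\ref{zero}).

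\begin{introthm}\label{introzero}
Suppose that the polarized surface $X$ is not superspecial. Then every horizontal primitive de Rham class with non-zero square on the polydisc of lifts of $X$ lies in $F^1$ at some point.
\end{introthm}

The reason is that a function without zeros on an open polydisc is bounded, while Frobenius forces bounded horizontal classes to be isotropic. At the point given by the theorem, $f$ lifts to characteristic $0$, and the Lefschetz $(1,1)$ theorem applies. We never compare the Frobenius of the surface with that of the abelian variety, which is why no $p$-adic comparison theorem is needed.

Our use of Frobenius is modelled on Deligne's proof that line bundles lift~\cite{Del81}. The device of lifting an endomorphism to obtain a Hodge class goes back to \cite{Nyg83,NO85}. Hamacher, Yang and Zhao~\cite{HYZ} have a different way around \'etaleness, which uses global monodromy and retains the integral canonical models.

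\subsection*{From Tate classes to special endomorphisms}
Following \cite{MP15}, we add a positive definite space to the primitive cohomology, so that some special endomorphisms exist from the start. A Tate class orthogonal to all special endomorphisms then yields an unbounded sequence of unipotent elements commuting with $\Gamma$. The corresponding isogenies produce infinitely many pairs consisting of an abelian variety and a space of special endomorphisms, and this contradicts a finiteness statement (\ref{finite}).

This is a form of Tate's argument for abelian varieties. Kisin~\cite{Kis17} adapted that argument to Shimura varieties, and Kisin, Madapusi Pera and Shin~\cite{KMS22} showed that one can work with a naive normalization in place of a good integral model. We borrow that idea. The explicit unipotent elements replace the group theory of these papers, and treat all finitely generated fields of characteristic $p$ at once.

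\subsection*{Further remarks}
We construct the Kuga-Satake family that we need by the monodromy method of Deligne~\cite{Del72} and Andr\'e~\cite{And96}; cf.~also \cite{Riz10}. We do not recover the results of \cite{MP15} on the geometry of the moduli space. The recent preprints \cite{OAI26} announce the algebraicity of the Kuga-Satake correspondence and the Tate conjecture for abelian varieties over finite fields. We make no use of them.

\subsection*{Notational conventions}
Throughout, $p$ is a prime, $\kappa$ is the algebraic closure of a finitely generated field of characteristic $p$, and $W=W(\kappa)$, with Frobenius $\sigma$. We identify an algebraic closure of $W[1/p]$ with $\CC$. The letter $K$ denotes a finite extension of $W[1/p]$ in $\CC$; its ring of integers $\OO_K$ has residue field $\kappa$. Every complex variety is thus defined over some $K$. A complex abelian variety has \textbf{good reduction} if it comes from an abelian scheme over some $\OO_K$.

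We write $\End^0=\End\otimes\Q$, and $V_q=V\otimes\Q_q$ for a $\Q$-vector space $V$ and a prime $q$. We set $(r,n)=(2,4)$ if $p$ is odd and $(r,n)=(3,3)$ if $p=2$. Finally, $\mathscr{A}$ is the fine moduli scheme over $\Z_{(p)}$ of polarized abelian schemes with a trivialization of their $n$-torsion. The dimension and the degree will be clear from context.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Deformations of K3 surfaces}

The facts recalled in (\ref{def}) and (\ref{crystal}) can be found in \cite[\S\S1--2]{Del81} and \cite[\S\S1--2]{Ogu79}.

\subsection{}\label{def}
Fix $d>0$, and let $\mathsf{M}$ be the stack over $\Z_{(p)}$ of K3 surfaces with a primitive polarization of degree $2d$. It is Deligne-Mumford and of finite type~\cite{Riz06}. Let $(X,\xi)$ be a $\kappa$-point of $\mathsf{M}$. We also write $\xi$ for the Chern class of the polarization in any cohomology theory.

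The space $H^2_{\dR}(X/\kappa)$ has dimension $22$ and a perfect pairing. Its Hodge filtration consists of a line $F^2$ and of $F^1=(F^2)^\perp$, and $\xi$ is a non-zero element of $F^1$. The deformation space of $X$ is formally smooth over $W$ of relative dimension $20$, and the Gauss-Manin connection identifies its tangent space with $\Hom(F^2,F^1/F^2)$. Inside it, the deformation space of $(X,\xi)$ is cut out by one equation, and its tangent vectors are the maps with image orthogonal to $\xi$.

Call $(X,\xi)$ \textbf{superspecial} if $\xi\in F^2$. Removing the superspecial points from $\mathsf{M}$ leaves an open sub-stack $\Msm\supset\mathsf{M}_\Q$, smooth over $\Z_{(p)}$ of relative dimension $19$.

\subsection{}\label{crystal}
Suppose that $(X,\xi)$ is not superspecial, and let $R=W[[t_1,\dots,t_{19}]]$ be its deformation ring. Let $\bm{H}$ be the second de Rham cohomology of the universal deformation, $\nabla$ its connection, and $\omega$ a generator of $F^2\bm{H}$. Write $\partial_i=\partial/\partial t_i$ and $\nabla_i=\nabla_{\partial_i}$. The class $\xi$ is horizontal and lies in $F^1\bm{H}=\omega^\perp$. The module $\bm{P}=\xi^\perp$ is a direct summand of rank $21$, with dual $\bm{P}^\vee=\bm{H}/R\xi$. Since $\xi^2\ne0$, we have $\bm{P}[1/p]=\bm{P}^\vee[1/p]$, and so $\bm{P}^\vee$ has a pairing with values in $(2d)^{-1}R$.

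Extend $\sigma$ to $R$ by $t_i\mapsto t_i^p$. The crystalline Frobenius is a $\sigma$-linear map $\varphi:\bm{H}\to\bm{H}$ that preserves horizontal sections and satisfies
\begin{equation}\label{frob}
 \langle\varphi a,\varphi b\rangle=p^2\sigma\langle a,b\rangle,\qquad \varphi\xi=p\xi,\qquad \varphi^{-1}(p\bm{H})=F^1\bm{H}+p\bm{H}.
\end{equation}
The last equality holds because, modulo $p$, the map $\varphi$ is the projection to $\bm{H}/F^1\bm{H}$ followed by an injective $p$-linear map. The same relations hold in $H^2_{\mathrm{cris}}(X/W)$, whether or not $(X,\xi)$ is superspecial.

\begin{lem}\label{generate}
The elements $\omega$, $\nabla_i\omega$ and $\nabla_i\nabla_j\omega$ generate $\bm{P}$.
\end{lem}
\begin{proof}
They lie in $\bm{P}$ because $\xi$ is horizontal. Work modulo the maximal ideal of $R$. By (\ref{def}), the $\nabla_i\omega$ span a hyperplane in the non-degenerate $20$-dimensional space $F^1/F^2$. Such a hyperplane is not totally isotropic, so some $\langle\nabla_i\omega,\nabla_j\omega\rangle=-\langle\omega,\nabla_i\nabla_j\omega\rangle$ is non-zero. Then $\nabla_i\nabla_j\omega\notin F^1$, so our elements span a space of dimension $21$. Now apply Nakayama's lemma.
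\end{proof}

For a horizontal section $a$ of $\bm{P}^\vee$, define its \textbf{period} to be $\theta_a=\langle a,\omega\rangle$. The values of $a$ on the generators in (\ref{generate}) are then
\begin{equation}\label{values}
 \theta_a,\qquad\partial_i\theta_a,\qquad\partial_i\partial_j\theta_a.
\end{equation}

\begin{lem}\label{isotropic}
The $W$-module $U$ of horizontal elements of $\bm{P}^\vee$ is totally isotropic.
\end{lem}
\begin{proof}
An element of $U$ is determined by its value at $t=0$, so $U$ is free of finite rank. It is stable under $\varphi$. We claim that $\varphi$ is injective on $U/pU$.

Suppose that $a\in U$ and $\varphi a\in pU$. Lift $a$ to $\tilde a\in\bm{H}$, so that $\varphi\tilde a\equiv c\xi\pmod p$ for some $c\in R$. As $(X,\xi)$ is not superspecial, there is $b\in F^1\bm{H}$ with $\langle\xi,b\rangle=1$. By (\ref{frob}), the element $b'=p^{-1}\varphi b$ lies in $\bm{H}$, and
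\[
 \langle\xi,b'\rangle=1,\qquad\langle\varphi\tilde a,b'\rangle=p\,\sigma\langle\tilde a,b\rangle.
\]
Hence $c\in pR$ and $\varphi\tilde a\in p\bm{H}$. By (\ref{frob}) again, $\tilde a\in F^1\bm{H}+p\bm{H}$; that is, $\theta_a\in pR$. So all the values (\ref{values}) lie in $pR$. This gives $a\in p\bm{P}^\vee\cap U=pU$, proving the claim.

Since $\kappa$ is perfect, it follows that $\varphi$ is bijective on $U$. The finitely generated $W$-module $\langle U,U\rangle\subset W[1/p]$ therefore equals $p^2\langle U,U\rangle$, and so it is zero.
\end{proof}

Let $D$ be the rigid generic fiber of $\Spf R$. It is an open unit polydisc, and its $K$-points are the lifts of $(X,\xi)$ to $\OO_K$.

\begin{thm}\label{zero}
Let $a$ be a horizontal analytic section of $\bm{P}$ over $D_K$ with $\langle a,a\rangle\neq0$. Then there is a point $z$ of $D$, defined over a finite extension of $K$, with $a(z)\in F^1$.
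\end{thm}
\begin{proof}
Otherwise $\theta_a=\sum_I c_It^I$ has no zero. It is then a unit on every closed polydisc of radius $\epsilon<1$ in $p^{\Q}$, so $|c_I|\epsilon^{|I|}\leq|c_0|$ for all $I$. Letting $\epsilon\to1$, we find that the $c_I$ are bounded; that is, $\theta_a\in R\otimes_WK$. All the values (\ref{values}) then lie in $R\otimes_WK$, so $a\in\bm{P}^\vee\otimes_WK$. Being horizontal, $a$ lies in $U\otimes_WK$. This contradicts (\ref{isotropic}).
\end{proof}

The next lemma will dispose of the superspecial points. Recall that $X$ is \textbf{supersingular} if all slopes of $H^2_{\mathrm{cris}}(X/W)$ equal $1$ or, equivalently, if its formal Brauer group has infinite height. We use two results of Artin. In a family of polarized K3 surfaces, the supersingular locus is closed, of codimension at most $10$ at each of its points~\cite[\S7]{Art74}. In a connected family of supersingular K3 surfaces, the geometric Picard number is constant~\cite[\S1]{Art74}.

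\begin{lem}\label{superspecial}
If $(X,\xi)$ is superspecial, then $X$ has the same Picard number as some supersingular surface in $\Msm(\overline{\F}_p)$.
\end{lem}
\begin{proof}
Work in an \'etale chart of $\mathsf{M}_{\overline{\F}_p}$; it has dimension at least $19$ at each point. Along a smooth curve of superspecial points, $F^2$ would be generated by the horizontal section $\xi$, and by (\ref{def}) the tangent vectors of the curve would vanish. So the superspecial locus is finite (cf.~\cite[\S2]{Ogu79}), and we may assume that $\kappa=\overline{\F}_p$.

Since $\xi$ spans $F^2$, the lattice $H'=\{a\in H^2_{\mathrm{cris}}(X/W):\langle a,\xi\rangle\in pW\}$ is the pre-image of $F^1$. For $a\in H'$, (\ref{frob}) shows that $p^{-1}\varphi a$ is integral and that $\langle p^{-1}\varphi a,\xi\rangle=\sigma\langle a,\xi\rangle$. So $p^{-1}\varphi$ preserves $H'$. All slopes are therefore at least $1$, and by duality they equal $1$. By Artin's results, $X$ lies on an irreducible curve of supersingular surfaces with constant Picard number. All but finitely many points of this curve lie in $\Msm$.
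\end{proof}

\section{Special endomorphisms}

\subsection{}\label{clifford}
We recall the Kuga-Satake construction over $\CC$; cf.~\cite{Del72}. Let $(V,Q)$ be a quadratic space over $\Q$ of signature $(m,2)$ with $m\geq3$. Let $C(V)$ be its Clifford algebra, $C^+(V)$ the even part, and $c\mapsto c^*$ the anti-involution fixing $V$. For $v,w\in V$ we have $v^2=Q(v)$, and we put $[v,w]=vw+wv$. The group $\GSpin(V)$ consists of the units of $C^+(V)$ that normalize $V$, and $\Spin(V)$ is the sub-group where $g^*g=1$.

Let $H$ be $C(V)$ viewed as a left module over itself. Then $V\subset\End(H)$, and
\begin{equation}\label{trace}
 \tr(vw)=\tfrac12\dim H\cdot[v,w].
\end{equation}
Orthogonal vectors $e_1,e_2\in V_\R$ with $Q(e_1)=Q(e_2)=-1$ give a complex structure $J=e_1e_2$ on $H_\R$. It makes $V$ a sub-Hodge structure of $\End(H)$, with $V^{1,-1}$ spanned by $e_1+ie_2$. Fix a connected component $\Omega$ of the space of such $J$. It is an orbit of $\Spin(V)(\R)$.

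If $\delta$ is the product, in a suitable order, of two orthogonal negative vectors of $V$, then $\psi(a,b)=\tr(a^*b\delta)$ is an alternating form on $H$ that polarizes every $J\in\Omega$. It is invariant under $\Spin(V)$, and the elements of $V$ are self-adjoint for it.

\subsection{}\label{shimura}
Fix a lattice $\Lambda\subset H$, and scale $\psi$ so that it is integral on $\Lambda$. Let $\Delta\subset\Spin(V)(\Q)$ consist of the elements that preserve $\Lambda$ and act trivially on $\Lambda/n\Lambda$. Then $Y=\Delta\backslash\Omega$ is a smooth complex variety. It carries a polarized abelian scheme $\mathcal{B}$ with fibers $(H_\R/\Lambda,J)$, and the classifying map $Y\to\mathscr{A}_\CC$ is finite; cf.~\cite{Bor72} and \cite[1.15]{Del71b}. The sub-space $V\subset\End(H)$ is stable under $\Delta$. By the regularity of the Gauss-Manin connection~\cite{Del70}, it defines a horizontal algebraic sub-bundle $\bm{V}\subset\End\bigl(H_1^{\dR}(\mathcal{B}/Y)\bigr)$.

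\subsection{}\label{dieudonne}
We need the following standard facts; cf.~\cite[\S\S2--3]{BO83}. Let $\mathcal{C}$ be an abelian scheme over a complete Noetherian local flat $W$-algebra $(R',\mathfrak{m})$ with residue field $\kappa$, and let $D'$ be the rigid generic fiber of $\Spf R'$.
\begin{enumerate}
\item Every $f\in\End^0(\mathcal{C}_\kappa)$ induces a horizontal endomorphism $f_{\dR}$ of $H_1^{\dR}(\mathcal{C})$ over $D'$. This is compatible with base change, isogenies and duality. At each point of $D'$, the map $f\mapsto f_{\dR}$ is an injective homomorphism of algebras that preserves traces.
\item If $R'=\OO_K$, then $f$ lifts to $\End^0(\mathcal{C})$ if and only if $f_{\dR}$ preserves the Hodge filtration. In this case $f_{\dR}$ is the de Rham realization of the lift.
\end{enumerate}
For (1), a multiple of $f$ lifts uniquely over $R'/\mathfrak{m}^j$ by Drinfeld's rigidity lemma~\cite[\S1.1]{Kat81}. Since $(p^2)$ has divided powers, the lift acts horizontally on de Rham homology over the affinoid $|\mathfrak{m}^j|\leq|p^2|$, and these affinoids exhaust $D'$. Assertion (2) is Grothendieck-Messing theory for $\OO_K\to\OO_K/p^2$; cf.~\cite[3.15]{BO83}.

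\begin{defn}\label{special}
Let $y\in Y(\CC)$ be such that $\mathcal{B}_y$ has good reduction, and let $B_y$ be the reduction, a polarized abelian variety over $\kappa$. An element $f\in\End^0(B_y)$ is \textbf{special} if $f_{\dR}\in\End\bigl(H_1^{\dR}(\mathcal{B}_y)\bigr)$ lies in $\bm{V}_y$. We write $L_y$ for the $\Q$-vector space of special elements.
\end{defn}

\begin{lem}\label{positive}
If $f\in L_y$ is non-zero, then $f^2$ is a positive rational number.
\end{lem}
\begin{proof}
The square of $f_{\dR}$ is a scalar with rational trace, so $f^2\in\Q$. Since $f_{\dR}$ is self-adjoint for $\psi$, the Rosati involution fixes $f$. Hence $\tr(f^2)>0$.
\end{proof}

\begin{prp}\label{finite}
Let $B$ be a polarized abelian variety over $\kappa$. As $y$ ranges over the points with $B_y\simeq B$ as polarized abelian varieties, the pairs $(B_y,L_y)$ fall into finitely many isomorphism classes.
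\end{prp}
\begin{proof}
Choose $K$ over which $Y$, the map $Y\to\mathscr{A}_\CC$ and the sub-bundle $\bm{V}$ are defined. Let $\mathscr{Y}$ be the normalization of $\mathscr{A}_{\OO_K}$ in $Y_K$. It is finite over $\mathscr{A}_{\OO_K}$, so each $y$ in question specializes to a point $y_0\in\mathscr{Y}(\kappa)$. Only finitely many $y_0$ occur, since $B$ has finitely many level structures. The abelian variety $B_y$ is the fiber at $y_0$ of the universal family, and it suffices to show that $L_y$ also depends only on $y_0$.

Let $R'$ be the complete local ring of $\mathscr{Y}$ at $y_0$. It is normal, by excellence. It is therefore the ring of power-bounded functions on the generic fiber $D'$ of $\Spf R'$~\cite[7.4.1]{dJ95}, and so $D'$ is connected. Also, $D'$ is the open sub-space of $Y_K^{\mathrm{an}}$ of points specializing to $y_0$, and in particular it is smooth. For $f\in\End^0(B_y)$, the image of $f_{\dR}$ in $\End(H_1^{\dR})/\bm{V}$ is a horizontal section over $D'$. If it vanishes at one point, it vanishes everywhere.
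\end{proof}

\section{The Kuga-Satake abelian scheme over \texorpdfstring{$\Z_{(p)}$}{Z(p)}}

\subsection{}\label{setup}
Let $M$ be a connected affine scheme, \'etale over $\Msm$, and let $s\in M(\CC)$. Write $X_z$ for the surface attached to a point $z$ of $M$. Let $F$ be the field of constants of $M_\Q$, embedded in $\CC$ by $s$, and set $M_\CC=M_\Q\otimes_F\CC$. This is the connected component of $M\otimes\CC$ containing $s$. Let $\pi=\pi_1(M_\Q,s)$ and $\pitop=\pi_1(M_\CC(\CC),s)$.

Give $N=H^2(X_s,\Z(1))$ the quadratic form $Q(v)=-\frac12(v\cdot v)$, and let $P=\xi^\perp\subset N_\Q$; it has signature $(19,2)$. For each prime $q$, we have the monodromy representation $\rho_q:\pi\to\mathrm{O}(P_q)$. We apply (\ref{clifford}) to
\[
 V=P\oplus E,\qquad E=(\Q^5,\ x_1^2+\dots+x_5^2).
\]
A point $z$ of the universal cover of $M_\CC(\CC)$ gives a complex structure $J_z=e_1e_2\in C^+(P)_\R$, where $e_1+ie_2$ spans $H^{2,0}(X_z)$. We take $\Omega$ to be the component containing the $J_z$.

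\begin{prp}\label{ks}
After replacing $(M,s)$ by a pointed connected finite \'etale cover, there are an abelian scheme $A$ over $M$ and an identification $H_1(A_s,\Q)=H$ with the following properties:
\begin{enumerate}
\item The group $\pitop$ acts on $H$ through a lift $\pitop\to\Spin(P)(\Q)$ of its action on $P$, and the complex structure at $z$ is $J_z$.
\item For every prime $q$, the group $\pi$ acts on $H_q$ through a lift $\pi\to\GSpin(P)(\Q_q)$ of $\rho_q$.
\item Every element of $E\subset\End(H)$ comes from $\End^0(A)$.
\end{enumerate}
\end{prp}
\begin{proof}
Since $N$ is even and unimodular, $C^+(N)$ is an Azumaya algebra over an \'etale quadratic $\Z$-algebra~\cite[IV.2]{Knu91}. As $\Z$ has no non-trivial \'etale covers and has trivial Brauer group, $C^+(N)=\End(S)\times\End(S')$ with $S,S'\simeq\Z^{2^{10}}$. The algebra $C^+(P)$ is central simple of dimension $2^{20}$, so it projects isomorphically onto $\End(S_\Q)$. Thus $S_\Q$ is the spin representation of $\Spin(P)$, and is absolutely irreducible.

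As a $C^+(P)$-module, $H$ is a direct sum of copies of $S_\Q$. Since $E$ commutes with $C^+(P)$, it acts on this sum by rational matrices. So it suffices to construct an abelian scheme $A'$ satisfying (1) and (2) with $S_\Q$ in place of $H$, and to take for $A$ a power of $A'$.

\smallskip
\emph{Construction over $\CC$.} Let $\mathcal{K}\subset\Spin(P)(\Q_r)$ be the compact open sub-group that preserves $S\otimes\Z_r$ and acts trivially on $S/nS$. It does not contain $-1$, so it maps isomorphically onto an open sub-group of $\mathrm{O}(P_r)$. Since $r\neq p$, the representation $\rho_r$ factors through $\pi_1(M,s)$. After passing to a finite \'etale cover of $M$, it therefore lifts to $\tilde\rho:\pi\to\mathcal{K}$. Let $\bm{S}$ be the resulting lisse sheaf on $M_\Q$ with stalk $S\otimes\Z_r$.

In particular $\det\rho_r=1$. The character $\det\rho_q$ does not depend on $q$, by Chebotarev's theorem: on a model of $M_\Q$ of finite type over $\Z$, its value at a Frobenius element can be read off from the zeta function of the fiber. So, for every $q$, the group $\pi$ acts trivially on the center of $C^+(N\otimes\Z_q)$. It therefore acts on $\End(S\otimes\Z_q)$, through conjugation by any lifts to $\GSpin(P)(\Q_q)$. This defines a lisse sheaf of algebras $\bm{E}_q$ on $M_\Q$.

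Let $\gamma\in\pitop$, and lift its action on $P$ to $\tilde\gamma\in\GSpin(P)(\Q)$. This element normalizes $\End(S)$, so after scaling it we have $\tilde\gamma S=S$. Now $\tilde\rho(\gamma)=c\tilde\gamma$ with $c\in\Q_r^\times$. Taking determinants shows that $c$ is a root of unity, and so $c=\pm1$, as $r\leq3$. Hence $\tilde\rho(\pitop)$ lies in $\Spin(P)(\Q)$ and preserves $S$. The complex structures $J_z$ make this local system a variation of Hodge structures, polarized by a restriction of $\psi$. By \cite{Bor72}, it is the homology of an abelian scheme $A'$ over $M_\CC$. By construction,
\begin{equation}\label{tate}
 T_rA'=\bm{S}|_{M_\CC},\qquad\underline{\End}(T_qA')=\bm{E}_q|_{M_\CC}\quad\text{for all }q.
\end{equation}

The period map of $M_\CC$ is algebraic, and it is dominant by the local Torelli theorem. So the image of $\pitop$ has finite index in $\mathrm{O}(P\cap N)$; cf.~\cite[6.4]{Del72}. Hence $\tilde\rho(\pitop)$ is Zariski dense in $\Spin(P)$. By Schur's lemma, the Skolem-Noether theorem, and the absence of characters of $\Spin(P)$, we get:
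\begin{itemize}
\item[$(*)$] The only endomorphisms of $S\otimes\Q_q$ commuting with $\pitop$ are the scalars. The only algebra automorphism of $\End(S\otimes\Q_q)$ commuting with $\pitop$ is the identity.
\end{itemize}
In particular, $\Hom(A',A'^\vee)$ has rank $1$, and is generated by a unique polarization $\lambda$. The trivialization of $\bm{S}/n\bm{S}$ gives a level structure $\eta$ on $A'$.

\smallskip
\emph{Descent to $M_\Q$.} Let $\tau\in\Aut(\CC/F)$. As $\bm{S}$ and $\bm{E}_q$ are defined on $M_\Q$, the identifications (\ref{tate}) also hold for $\tau^*A'$. By $(*)$ for $q=r$, the maps of local systems $H_1(\tau^*A',\Q)\to H_1(A',\Q)$ form a line. By the theorem of the fixed part, this line is a Hodge structure of weight $0$, so it has type $(0,0)$. It is therefore spanned by an isogeny $\mu:\tau^*A'\to A'$; cf.~\cite[4.1.2, 4.4.3]{Del71a}.

By $(*)$, conjugation by $\mu$ is the identity on $\bm{E}_q\otimes\Q$. So the lattices $\mu(T_q\tau^*A')$ and $T_qA'$ have the same ring of endomorphisms, and are proportional for every $q$. After multiplying $\mu$ by a rational number, we may assume that it is an isomorphism. It acts on $\bm{S}$ by a scalar in $\Z_r^\times$. Since $(\Z/n)^\times=\{\pm1\}$, we can choose the sign of $\mu$ to make this scalar $1$ modulo $n$. Then $\mu$ is an isomorphism $\tau^*(A',\lambda,\eta)\simeq(A',\lambda,\eta)$.

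Thus the classifying map $M_\CC\to\mathscr{A}_\CC$ commutes with $\Aut(\CC/F)$, and $(A',\lambda,\eta)$ descends to $M_\Q$. We now have two actions of $\pi$ on the algebra $\End(S\otimes\Q_q)$, one from $A'$ and one from $\bm{E}_q$. They agree on the geometric fundamental group, which is a normal sub-group, and so by $(*)$ they are equal. This gives (2).

\smallskip
\emph{Extension over $M$.} Consider an inertia group at a generic point of $M_{\F_p}$. It is killed by $\rho_r$, so by (2) it acts on $T_rA'$ by scalars. These preserve the Weil pairing and are $1$ modulo $n$, so they equal $1$. By the N\'eron-Ogg-Shafarevich criterion~\cite[7.4/5]{BLR90}, $A'$ extends over an open sub-scheme containing $M_\Q$ and all generic points of $M_{\F_p}$. Vasiu and Zink~\cite[Corollary 5]{VZ10} show that every abelian scheme over such an open sub-scheme of a smooth $\Z_{(p)}$-scheme extends over the whole scheme.
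\end{proof}

\subsection{}\label{realizations}
By (\ref{ks}), the inclusion $P\subset\End(H)$ spreads out to an embedding $\iota$ of the primitive part of $H^2(X_z)(1)$ into $\End(H_1(A_z))$, in three compatible senses. It is a map of variations of Hodge structures over $M_\CC$. It is a map of lisse $\Q_\ell$-sheaves over $M[1/\ell]$, since $\pi$ surjects onto the fundamental group of this normal scheme. Finally, by regularity~\cite{Del70}, it is a map of filtered algebraic vector bundles with connection over $M_\CC$, and as such it is defined over some $K$.

Suppose now that $s$ comes from a point of $M(W)$, with reduction $x\in M(\kappa)$. For $\ell\neq p$, this identifies $T_\ell A_x\otimes\Q$ with $H_\ell$, and the primitive part of $H^2(X_x,\Q_\ell(1))$ with $P_\ell$. Take $\Lambda=H_1(A_s,\Z)$ in (\ref{shimura}). Then $A_s=\mathcal{B}_y$, where $y$ is the class of $J_s$, and $A_x=B_y$. We set $L=L_y\subset\End^0(A_x)$. By (\ref{ks})(3), we have $E\subset L$.

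\begin{thm}\label{divisors}
Let $\ell\neq p$, and let $f\in L$ be orthogonal to $E$. Then the $\ell$-adic realization of $f$ lies in $P_\ell$, and is the Chern class of an element of $\Pic(X_x)\otimes\Q$.
\end{thm}
\begin{proof}
We may assume that $f\ne0$. The complete local ring of $M\otimes W$ at $x$ is the deformation ring $R$ of (\ref{crystal}), and $s$ is a point of $D$. Since $R\otimes_W\CC$ is a domain, its spectrum maps to $M_\CC$. So, for some $K$, the map $\iota$ identifies $\bm{P}$ with a horizontal sub-bundle of $\End(H_1^{\dR}(A))$ over $D_K$.

By (\ref{dieudonne})(1), $f$ gives a horizontal section $f_{\dR}$ of $\End(H_1^{\dR}(A))$ over $D_K$. It lies in $\iota(\bm{P})$ at $s$, and hence everywhere. Write $f_{\dR}=\iota(a)$. By (\ref{positive}), $\langle a,a\rangle\neq0$. By (\ref{zero}), after enlarging $K$, there is a lift $z\in M(\OO_K)$ of $x$ with $a(z)\in F^1$. Then $f_{\dR}(z)$ preserves the Hodge filtration, and by (\ref{dieudonne})(2), $f$ lifts to $\tilde f\in\End^0(A_z)$.

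View $z$ as a complex point. The Betti realization of $\tilde f$ is rational, has type $(0,0)$, and lies in the complexified image of $\iota$. It is therefore the image of a rational Hodge class on $X_{z,\CC}$. By the Lefschetz $(1,1)$ theorem, a multiple of this class comes from a line bundle. After enlarging $K$ again, the line bundle extends over $\OO_K$. Its restriction to $X_x$ has the required class, because $\iota$ is a map of lisse $\ell$-adic sheaves over $M$.
\end{proof}

\section{The Tate conjecture}

\subsection{}\label{reduction}
Let $X$, $k$ and $\ell$ be as in Theorem~\ref{main}. The map in the theorem is injective by the Kummer sequence. Moreover, $\Pic(X_{\bar k})=\Pic(X_{k^{\sep}})$ and $\Pic(X)\otimes\Q=(\Pic(X_{k^{\sep}})\otimes\Q)^\Gamma$. So it suffices to show that every $\Gamma$-invariant class lies in $\Pic(X_{\bar k})\otimes\Q_\ell$. For this we may replace $k$ by any finite extension. We may thus assume that $X$ has a primitive polarization $\xi$, and consider only classes orthogonal to $\xi$.

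If $k$ has characteristic $0$, choose any prime $p$ and an embedding $\bar k\subset\CC$. If $k$ has characteristic $p$, take $\kappa=\bar k$, and assume for now that $(X_\kappa,\xi)$ is not superspecial. In both cases $X_{\bar k}=X_x$ for a $\bar k$-point $x$ of some $M$ as in (\ref{setup}). Let $s$ be $x$ in the first case, and a lift of $x$ to $W$ in the second. Lifts of $s$ to a finite \'etale cover are points of the same kind, so we may assume that $M$ carries an abelian scheme $A$ as in (\ref{ks}).

Enlarge $k$ so that $x$, the isomorphism $X_{\bar k}=X_x$, the polarization of $A_x$ and all its endomorphisms are defined over $k$. Then $\Gamma$ acts on $H_\ell=T_\ell A_x\otimes\Q$ and preserves $V_\ell=P_\ell\oplus E_\ell\subset\End(H_\ell)$. By (\ref{realizations}), its action on $P_\ell$ is its action on the primitive cohomology of $X$.

\begin{thm}[Tate, Zarhin, Mori]\label{zarhin}
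Let $B$ be an abelian variety over a finitely generated field $k$ of characteristic $p$. Up to isomorphism, only finitely many polarized abelian varieties over $k$ of a given degree admit a $k$-isogeny to $B$ of degree prime to $p$.
\end{thm}
\begin{proof}
For the underlying abelian varieties, cf.~\cite[XII.2.4]{MB85} or \cite[1.1]{Zar14}. Each of them has finitely many polarizations of a given degree up to isomorphism~\cite[18.1]{Mil86}.
\end{proof}

\begin{thm}\label{tatespecial}
In the situation of (\ref{reduction}), suppose that $k$ has characteristic $p$. Then the $\ell$-adic realization identifies $L_\ell$ with $V_\ell^\Gamma$.
\end{thm}
\begin{proof}
By (\ref{positive}) and (\ref{divisors}), $L_\ell$ embeds in $V_\ell^\Gamma$ as a non-degenerate sub-space containing $E_\ell$. If the theorem fails, there is a non-zero $w\in V_\ell^\Gamma$ orthogonal to $L_\ell$. Choose $w'\in V_\ell$ orthogonal to $L_\ell$ with $[w,w']=1$. A quadratic form in five variables over $\Q_\ell$ is isotropic, so we can also choose $u,u'\in E_\ell$ with $u^2=0$ and $[u,u']=1$.

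For $i\geq1$, set
\[
 g_i=1+\ell^{-i}uw\in C^+(V_\ell).
\]
Since $uw=-wu$ and $u^2=0$, we have $g_i^*=1-\ell^{-i}uw=g_i^{-1}$. Conjugation by $g_i$ is an Eichler transformation: for $v\in V_\ell$,
\begin{equation}\label{eichler}
 g_ivg_i^{-1}=v+\ell^{-i}[w,v]\,u-\ell^{-i}[u,v]\,w-\ell^{-2i}Q(w)[u,v]\,u.
\end{equation}
So $g_i\in\Spin(V)(\Q_\ell)$. It commutes with $\Gamma$, because $u$ and $w$ do. If $T=\Lambda\otimes\Z_\ell=T_\ell A_x$, then the lattice $g_iT$ is therefore $\Gamma$-stable.

By strong approximation, $\Spin(V)(\Q)$ is dense in the finite ad\`elic points of $\Spin(V)$. So there is $\gamma_i\in\Spin(V)(\Q)$ such that $\gamma_iT=g_iT$ and $\gamma_i\Lambda[1/\ell]=\Lambda[1/\ell]$. Let $y_i\in Y(\CC)$ be the class of $\gamma_i^{-1}J_s\gamma_i$. Then $\gamma_i$ defines a quasi-isogeny $\mathcal{B}_{y_i}\to A_s$ which is invertible away from $\ell$, and which respects the polarizations and the fibers of $\bm{V}$. Hence $\mathcal{B}_{y_i}$ has good reduction. The induced quasi-isogeny $B_{y_i}\to A_x$ respects the polarizations, carries $L_{y_i}$ onto $L$, and carries $T_\ell B_{y_i}$ onto $g_iT$.

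As $g_iT$ is $\Gamma$-stable, $B_{y_i}$ descends to $k$ along with this quasi-isogeny, and hence along with its polarization. The degree of the polarization does not depend on $i$. By (\ref{zarhin}) and (\ref{finite}), \emph{the pairs $(B_{y_i},L_{y_i})$ fall into finitely many isomorphism classes}.

Let $\pr:\End(H_\ell)\to L_\ell$ be the orthogonal projection for the trace form. By (\ref{trace}), it restricts on $V_\ell$ to the orthogonal projection for $Q$. The set
\[
 \Sigma_i=\bigl\{\tr\bigl(\pr(a)\pr(b)\bigr):a,b\in\End_{\Z_\ell}(g_iT)\bigr\}\subset\Q_\ell
\]
is compact, and it depends only on the isomorphism class of $(B_{y_i},L_{y_i})$. So $\bigcup_i\Sigma_i$ is bounded.

Choose $c$ such that $\ell^cw'$ and $\ell^cu'$ preserve $T$. Their conjugates by $g_i$ preserve $g_iT$. By (\ref{eichler}),
\[
 \pr(g_iw'g_i^{-1})=\ell^{-i}u,\qquad\pr(g_iu'g_i^{-1})=u'-\ell^{-2i}Q(w)\,u.
\]
By (\ref{trace}), $\Sigma_i$ therefore contains $\frac12\dim H\cdot\ell^{2c-i}$. These numbers are unbounded in $\Q_\ell$, which is a contradiction.
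\end{proof}

\subsection{}
It remains to assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{main}]
Make the reductions of (\ref{reduction}).

Suppose that $k$ has characteristic $p$ and that $(X_\kappa,\xi)$ is not superspecial. By (\ref{tatespecial}), $P_\ell^\Gamma$ is spanned by the elements of $L$ orthogonal to $E$. By (\ref{divisors}), these are divisor classes.

Suppose next that $(X_\kappa,\xi)$ is superspecial. It is enough to show that $X_\kappa$ has Picard number $22$. By (\ref{superspecial}), we may replace $X$ by a surface over a finite field that is supersingular but not superspecial. The eigenvalues of Frobenius on $P_\ell$ are then algebraic numbers of absolute value $1$ at every place, so they are roots of unity. Frobenius acts semi-simply on the Tate module of an abelian variety, and hence on $P_\ell\subset\End(H_\ell)$. So a power of Frobenius acts trivially on $P_\ell$, and the previous case shows that the geometric Picard number is $22$.

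Finally, suppose that $k$ has characteristic $0$, where the argument is classical. Faltings's theorem~\cite[VI.3]{FW84} says that $\End(H_\ell)^\Gamma=\End^0(A_s)\otimes\Q_\ell$. Since $P$ and $\End^0(A_s)$ are both $\Q$-sub-spaces of $\End(H)$, we get
\[
 P_\ell^\Gamma=\bigl(P\cap\End^0(A_s)\bigr)\otimes\Q_\ell.
\]
The elements of $P\cap\End^0(A_s)$ are Hodge classes on $X_s$, so they are divisor classes by the Lefschetz $(1,1)$ theorem.
\end{proof}

\end{document}
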